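\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
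\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{{\rm i}}
\newcommand{\di}{\,{\rm d}}
\newcommand{\Dov}{D_{\rm ov}}

\begin{document}
\title{Discrete Dirac operators in Yang--Mills fields: Anderson localization and locality of the overlap operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the self-adjoint Wilson--Dirac operator in dimension $d\in\{2,3,4\}$, coupled to a gauge field drawn from the lattice Yang--Mills measure. Dynamical Wilson quarks of any mass are allowed. The gauge group is compact and connected, and simply connected if $d\geq3$, so four-dimensional lattice QCD is included. For weak coupling we prove Anderson localization and exponential dynamical localization in any given compact part of the spectral gap of the free operator. We deduce that Neuberger's overlap operator is exponentially local, both as a kernel and as a function of the gauge field. The constants are uniform in the volume and the coupling, and no admissibility condition is imposed on the field. This proves the weak coupling localization conjectured by Golterman and Shamir. For $SU(N)$ in four dimensions we also show that the gap is completely filled with spectrum, and that localization cannot hold uniformly in the energy or in the mass.
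\end{abstract}

\section{Introduction}

This paper concerns discrete Dirac operators in the random gauge fields of lattice gauge theory. Cornean, Garde, and Jensen~\cite{CGJ} showed that the symmetric difference approximation to the free Dirac operator fails to converge in the norm resolvent sense, and that it does converge once a multiple of the discrete Laplacian is added to the mass. The added term is the Wilson term; see~\cite{Na}. It removes fermion doubling at the price of chiral symmetry, in accordance with the Nielsen--Ninomiya theorem~\cite{NN}. The standard way to avoid both defects is Neuberger's overlap operator~\cite{N98}, which has no doublers and has an exact lattice form of chiral symmetry~\cite{GW,L98}. However, it is built from the \emph{sign} of the Wilson operator, so it is not a finite difference operator. It can be regarded as a discretization of a differential operator only if it is local on the scale of the mesh.

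Locality is known for gauge fields which are everywhere so flat that the Wilson operator has a spectral gap at zero~\cite{HJL}. The fields of lattice Yang--Mills theory are not of this kind, and the gap is closed at every coupling. Golterman and Shamir~\cite{GS} conjectured that at weak coupling the gap is replaced by an interval of Anderson localization, and that this keeps the overlap operator local. We prove both statements.

We now give the definitions needed to state the results. Let $d\in\{2,3,4\}$. Throughout, $G\subseteq U(N)$ is a closed connected subgroup, which is assumed simply connected if $d\geq3$. The main example is $d=4$, $G=SU(N)$. We scale the mesh size to one, and let $\bL$ denote either $\bZ^d$ or the torus $(\bZ/n\bZ)^d$, where $n$ is a multiple of four. A gauge field $U$ assigns an element $U_j(x)\in G$ to each link $(x,x+e_j)$. Its value on the plaquette $p$ spanned at $x$ by $e_i$ and $e_j$ is
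\begin{equation*}
U_p=U_i(x)U_j(x+e_i)U_i(x+e_j)^{-1}U_j(x)^{-1}.
\end{equation*}

Let $\alpha_0,\dots,\alpha_d$ be anticommuting self-adjoint unitary $\nu\times\nu$ matrices, with $\nu=2$ for $d=2$ and $\nu=4$ for $d=3,4$. On $\ell^2(\bL)\otimes\bC^\nu\otimes\bC^N$ put $(T_ju)(x)=U_j(x)u(x+e_j)$. For $r>0$ and $m\in\bR$ the Wilson--Dirac operator is
\begin{equation}\label{H}
H=H(U)=\sum_{j=1}^d\alpha_j\frac{T_j-T_j^*}{2\I}
+\alpha_0\Bigl(m+\frac r2\sum_{j=1}^d(2-T_j-T_j^*)\Bigr).
\end{equation}
For $U=1$, $r=2$, and $d=2,3$, the operator $h^{-1}H$ is the modified symmetric difference model of~\cite{CGJ}, with mesh size $h$ and mass $m/h$. The free operator on $\bZ^d$ has the spectral gap $(-\Delta,\Delta)$, where
\begin{equation}\label{Delta}
\Delta^2=\min_{\xi\in\bR^d}\omega(\xi),\qquad
\omega(\xi)=\sum_j\sin^2\xi_j+\Bigl(m+r\sum_j(1-\cos\xi_j)\Bigr)^2.
\end{equation}
We have $\Delta>0$ unless $m\in\{0,-2r,\dots,-2dr\}$. The overlap operator is
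\begin{equation*}
\Dov(U)=1+\alpha_0\sgn H(U).
\end{equation*}
It describes a single massless fermion when $-2r<m<0$.

On the torus the gauge field is distributed according to the probability measure
\begin{equation}\label{mu}
\di\mu_{\beta,n}=\frac1Z\,\e^{-\beta S(U)}W(U)\di U,\quad
S(U)=\sum_p\re\tr(1-U_p),\quad
W(U)=\prod_{k=1}^{N_f}\bigl(\det D_k(U)\bigr)^2.
\end{equation}
Here $\di U$ is the product of normalized Haar measures, and $\beta>0$ is the inverse coupling. The weight $W$ describes $N_f\geq0$ pairs of dynamical quarks. The operator $D_k$ is $\alpha_0H$ with $r=1$, an arbitrary mass $m_k\in\bR$, and antiperiodic boundary conditions; its determinant is real. The case $N_f=0$ is pure Yang--Mills theory. A \emph{limit state} is a weak limit point, as $n\to\infty$, of the laws of the periodically extended fields.

We write $\bE$ for expectation, $\abs{x-y}$ for the distance on $\bL$ given by the maximum norm, $1_x$ for the projection onto the site $x$, and $X(x,y)=1_xX1_y$. Our main result is the following.

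\begin{theorem}\label{thm1}
Let $m\notin\{0,-2r,\dots,-2dr\}$ and $0<E_0<\Delta$. There exist $s\in(0,1)$ and $\beta_0,n_0,C,c>0$, independent of the masses $m_k$, with the following property. Let $\beta\geq\beta_0$, and let $U$ be distributed according to $\mu_{\beta,n}$ with $n\geq n_0$, or according to a limit state.
\begin{enumerate}[\rm(i)]
\item For all $x,y\in\bL$ and all non-real $z$ with $\abs{\re z}\leq E_0$,
\begin{equation*}
\bE\norm{(H-z)^{-1}(x,y)}^s\leq C\e^{-c\abs{x-y}}.
\end{equation*}
\item For all $x,y\in\bL$,
\begin{equation*}
\bE\sup_f\norm{f(H)(x,y)}\leq C\e^{-c\abs{x-y}},
\end{equation*}
where $f$ runs over the Borel functions with $\abs f\leq1$ that vanish outside $(-E_0,E_0)$.
\item In a limit state, the spectrum of $H$ in $(-E_0,E_0)$ is almost surely pure point, with a basis of exponentially decaying eigenfunctions.
\end{enumerate}
\end{theorem}

The second theorem gives locality of the overlap operator. Put $\Lambda_L(x)=\{y:\abs{y-x}\leq L\}$. A link \emph{of} a set of sites is a link with both endpoints in that set.

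\begin{theorem}\label{thm2}
In the setting of Theorem~\ref{thm1}, zero is almost surely not an eigenvalue of $H$, so that the Ginsparg--Wilson relation $\alpha_0\Dov+\Dov\alpha_0=\Dov\alpha_0\Dov$ holds. Moreover,
\begin{align}
\bE\norm{\Dov(x,y)}&\leq C\e^{-c\abs{x-y}},\label{loc1}\\
\bE\sup_{\widetilde U}\norm{(\Dov(\widetilde U)-\Dov(U))1_x}&\leq C\e^{-cL},\qquad L=1,2,\dots,\label{loc2}
\end{align}
where $\widetilde U$ runs over all gauge fields which agree with $U$ on the links of $\Lambda_L(x)$.
\end{theorem}

The constants do not depend on $\beta$ or on the volume. Thus the range of the overlap operator is $O(h)$ at mesh size $h$, however $\beta$ and the volume tend to infinity as $h\to0$. By~\eqref{loc2}, the topological charge density $-\frac12\tr(\sgn H)(x,x)$ is also an exponentially local function of the gauge field.

The third theorem contains two negative results. Part~(i) shows that the preceding theorems cannot be obtained from a spectral gap, and that the point spectrum in Theorem~\ref{thm1} is dense. Part~(ii) shows that the localized region ends, both in the energy and in the mass. Let $P_{m',E}$ be the spectral projection for $(-\infty,E)$ of the operator~\eqref{H} with mass $m'$.

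\begin{theorem}\label{thm3}
Let $d=4$, $G=SU(N)$ with $N\geq2$, and $-2r<m<0$.
\begin{enumerate}[\rm(i)]
\item For every $\beta>0$ and every limit state, $[-\Delta,\Delta]\subseteq\sigma(H)$ almost surely.
\item If $\beta$ is large enough, the following holds for almost every ergodic component of a limit state. A bound
\begin{equation}\label{unif}
\bE\norm{P_{m',E}(x,y)}\leq C\e^{-c\abs{x-y}},\qquad x,y\in\bZ^4,
\end{equation}
with fixed $C,c>0$ \emph{does not hold} for all $(m',E)\in\{m\}\times[0,\infty)$. Neither does it hold for all $(m',E)\in[m,m_+]\times\{0\}$, for any $m_+>0$.
\end{enumerate}
\end{theorem}

We do not prove that extended states exist, and we make no attempt to estimate $\beta_0$. The results do not cover $G=U(1)$ for $d\geq3$, or measures containing the determinant of $\Dov$ itself.

Two obstacles prevent the use of the usual localization proofs. The operator is not monotone in the random variables, and these variables are strongly dependent, with no mixing estimate at our disposal. We proceed as follows. The rare defects of the gauge field can be repaired without changing the field elsewhere, because $\pi_j(G)=0$ for $j\leq d-2$. The repaired operator has a gap. An expansion of Cramer's rule then bounds the Green's function by a sum over sets of defects, in which each term contains the factor by which the determinant changes when those defects are repaired. A partly repaired field is again a gauge field, so this factor is a quotient of two values of one polynomial. Its fractional moments can be bounded whatever the remaining links are. No spectral averaging and no decoupling of expectations is needed.

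Hern\'andez, Jansen, and L\"uscher~\cite{HJL} proved locality of $\Dov$ under the admissibility condition $\sup_p\norm{1-U_p}<1/30$, and Neuberger~\cite{N00} improved the constant. The paper~\cite{HJL} also treats an isolated eigenvalue near zero, and gives numerical evidence for the Yang--Mills measure. Local defects carrying zero modes were exhibited in~\cite{BNN}, and the mobility edge was studied numerically in~\cite{GSS}. To our knowledge neither localization nor locality has been proved before for the measure~\eqref{mu}. The convergence results in~\cite{CGJ,Na,SU} and the lattice index theorems in~\cite{Ad,Ao} concern free operators or fixed regular backgrounds.

Fractional moments were introduced by Aizenman and Molchanov~\cite{AM}. Localization for certain abelian random magnetic fields on $\bZ^2$ was proved in~\cite{KNNN,EH}. The use of analyticity in place of monotonicity is due to Bourgain~\cite{Bo}, and polynomial estimates were combined with fractional moments at strong disorder in~\cite{ETV,ESS}. These works start from independent random variables. Our expansion has the form of the Glimm--Jaffe--Spencer cluster expansion~\cite{GJS}, with a probabilistic bound on the ratio of partition functions. The repair is related to L\"uscher's interpolation of lattice gauge fields~\cite{L82}. The comparison of two boxes in section~\ref{sectLoc} follows~\cite{DK,ETV}, and Theorem~\ref{thm3}(ii) uses the index argument known from the quantum Hall effect~\cite{AG,PS}.

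Section~\ref{sectPrelim} contains deterministic preliminaries, and section~\ref{sectYM} the two properties of the measure that are used. The repair is constructed in section~\ref{sectRepair}, and the main estimate is proved in section~\ref{sectFM}. Theorems~\ref{thm1}, \ref{thm2}, and~\ref{thm3} are proved in sections~\ref{sectLoc}, \ref{sectOv}, and~\ref{sectNeg}.

\section{Preliminaries}\label{sectPrelim}

We fix $d,G,N_f,r,m,E_0$, and a number $E_1\in(E_0,\Delta)$. Constants $C,c>0$ may depend on these data and may change from line to line. Unless indicated, they do not depend on $\beta$, $n$, $U$, or the masses $m_k$. Note that $\norm{H(U)}\leq C$.

\subsection{Flat gauge fields}

A gauge transformation $g\colon\bL\to G$ replaces $U$ by $U^g_j(x)=g(x)U_j(x)g(x+e_j)^{-1}$, and $H(U^g)=gH(U)g^{-1}$. We call $U$ \emph{$\varepsilon$-flat} on a set if $\norm{U_p-1}\leq\varepsilon$ for all plaquettes in that set. If $U$ is $\varepsilon$-flat on a box with sides at most $\ell$, then
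\begin{equation}\label{axial}
\norm{U^g_j(x)-1}\leq d\ell\varepsilon\quad\text{on all links of the box}
\end{equation}
in the axial gauge. In this gauge $g(x)$ is the parallel transport from a corner along the path that adjusts the coordinates one after another. Each $U_j^g(x)$ is then a product of at most $d\ell$ conjugates of plaquette variables or their inverses.

\begin{lemma}\label{lemmaGap}
There exist $\varepsilon>0$ and $n_0$ such that $\norm{H(U)u}\geq E_1\norm u$ for all $u$, whenever $U$ is $\varepsilon$-flat on $\bZ^d$ or on a torus with $n\geq n_0$.
\end{lemma}
\begin{proof}
Choose a real function $\chi$ supported in a cube of side $\ell$, with $\sum_x\chi(x)^2=1$ and $\sum_x\abs{\chi(x+e_j)-\chi(x)}^2\leq C\ell^{-2}$. Its translates $\chi_y$ satisfy
\begin{equation*}
\sum_y\norm{\chi_yu}^2=\norm u^2,\qquad
\sum_y\norm{[H,\chi_y]u}^2\leq C\ell^{-2}\norm u^2.
\end{equation*}
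By~\eqref{axial} on a cube of side $\ell+2$ we have $\norm{H\chi_yu}\geq(\Delta-C\ell\varepsilon)\norm{\chi_yu}$. Taking the $\ell^2$-norm in $y$ gives $\norm{Hu}\geq(\Delta-C\ell\varepsilon-C\ell^{-1})\norm u$. Choose $\ell$ large, and then $\varepsilon$ small.
\end{proof}

This $\varepsilon$ is kept fixed from now on, and all tori have $n\geq n_0$.

\subsection{Restrictions with an absorbing boundary}

The restriction of $H$ to a box may have boundary states in the gap, even for $U=1$. We remove them by absorption. For a finite set $\Lambda\subseteq\bL$, let $\partial\Lambda$ consist of the sites of $\Lambda$ with a neighbour outside $\Lambda$. On functions supported in $\Lambda$ define
\begin{equation*}
M_\Lambda(U,z)=1_\Lambda(H(U)-z)1_\Lambda\mp\I1_{\partial\Lambda},
\qquad R_\Lambda(U,z)=M_\Lambda(U,z)^{-1},
\end{equation*}
with the upper sign for $\im z\geq0$ and the lower sign otherwise. These matrices depend only on the links of $\Lambda$. For $u$ supported in $\Lambda$ we have
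\begin{gather}
\abs{\im\ip u{M_\Lambda u}}=\abs{\im z}\norm u^2+\norm{1_{\partial\Lambda}u}^2,\label{diss}\\
(H-z)u=M_\Lambda u+Y1_{\partial\Lambda}u,\qquad Y=\pm\I+1_{\bL\setminus\Lambda}H,\quad\norm Y\leq C.\label{geom}
\end{gather}
In particular $\norm{R_\Lambda}\leq\abs{\im z}^{-1}$.

\begin{lemma}\label{lemmaCT}
There exist $C,\kappa>0$ such that, for all $\Lambda$, all $z$ with $\abs{\re z}\leq E_0$, and all $U$ which are $\varepsilon$-flat on $\bL$, the matrix $M_\Lambda$ is invertible and
\begin{equation*}
\norm{R_\Lambda(x,y)}\leq C\e^{-2\kappa\abs{x-y}}.
\end{equation*}
\end{lemma}
\begin{proof}
Lemma~\ref{lemmaGap}, \eqref{geom}, and~\eqref{diss} give
\begin{equation*}
(E_1-E_0)\norm u\leq\norm{M_\Lambda u}+C\norm{M_\Lambda u}^{1/2}\norm u^{1/2}.
\end{equation*}
Hence $\norm{R_\Lambda}\leq C$. We finish with the Combes--Thomas argument. Conjugation by $\e^{2\kappa\abs{\,\cdot\,-y}}$ changes $M_\Lambda$ by $O(\kappa)$ in norm, so for small $\kappa$ the conjugated matrix also has a uniformly bounded inverse.
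\end{proof}

\subsection{Polynomials on the gauge group}

We say that $Q\colon G^k\to\bC$ has \emph{partial degree} at most $q$ if it is a polynomial in the matrix entries and their complex conjugates, of degree at most $q$ in each of the $k$ variables. A link variable occurs in at most $2\nu N$ rows of $H$, and it occurs linearly. Hence $\det M_\Lambda$ and $\det D_k$ have partial degree at most $2\nu N$.

\begin{lemma}\label{lemmaPoly}
Fix $q$. The following holds for all $k$ and all $Q\not\equiv0$ on $G^k$ of partial degree at most $q$.
\begin{enumerate}[\rm(i)]
\item To each non-empty open set $O\subseteq G$ there corresponds a constant $C_O$, such that
\begin{equation*}
\sup\abs Q\leq C_{O_1}\cdots C_{O_k}\int_{O_1\times\dots\times O_k}\abs Q\di U.
\end{equation*}
\item There exist $s_0\in(0,1)$ and $C$, depending only on $G$ and $q$, such that
\begin{equation*}
\int_{G^k}\Bigl(\frac{\sup\abs Q}{\abs{Q(U)}}\Bigr)^{s_0}\di U\leq C^k.
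\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
For $k=1$ the functions $Q$ form a finite dimensional space of analytic functions on a connected manifold, so $\int_O\abs Q$ is a norm on this space. Applying the resulting inequality in each variable proves~(i).

For~(ii), first let $F$ be a trigonometric polynomial of degree at most $q'$ in one variable. Then $\abs{F(\theta)}=a\prod_i\abs{\e^{\I\theta}-\zeta_i}$ with at most $2q'$ factors, and $\sup\abs F\leq a\prod_i(1+\abs{\zeta_i})$. The mean over $\theta$ of $(1+\abs\zeta)^{1/2}\abs{\e^{\I\theta}-\zeta}^{-1/2}$ is bounded uniformly in $\zeta\in\bC$. With $s_0=1/(4q')$, H\"older's inequality gives
\begin{equation}\label{onevar}
\frac1{2\pi}\int_0^{2\pi}\abs{F(\theta)}^{-s_0}\di\theta\leq C\abs{F(\theta^0)}^{-s_0}\quad\text{for every }\theta^0.
\end{equation}
An inequality of this form can be applied to one variable at a time. It therefore extends to $l$ variables with the same $s_0$ and the constant $C^l$.

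Rational directions are dense in the Lie algebra of each maximal torus. Hence the Lie algebra of $G$ has a basis of elements $X$ with $\e^{2\pi X}=1$. The product of the corresponding circles contains a neighbourhood of the identity, and a finite power of this neighbourhood equals $G$. So there are such elements $X_1,\dots,X_l$ for which $\gamma(\theta)=\e^{\theta_1X_1}\cdots\e^{\theta_lX_l}$ maps onto $G$.

Let $k=1$ and $U\in G$. The function $\theta\mapsto Q(U\gamma(\theta))$ is a trigonometric polynomial of bounded degree, and its modulus has supremum $\sup\abs Q$. Apply~\eqref{onevar} in $l$ variables, integrate over $U$, and use the invariance of Haar measure. This gives $\int_G\abs Q^{-s_0}\di U\leq C\abs{Q(U^0)}^{-s_0}$ for every $U^0\in G$. Applying this to one variable at a time proves~(ii).
\end{proof}

It is essential below that $s_0$ does not depend on $k$.

\section{The Yang--Mills measure}\label{sectYM}

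For a finite set $\cL$ of links, $\di U_\cL$ denotes Haar measure in the variables belonging to $\cL$.

\begin{lemma}\label{lemmaYM}
There exist $C_0>0$ and, for each integer $b\geq1$, constants $a_b,C_b>0$ such that the following holds for all $\beta>0$. Let $\mu$ be $\mu_{\beta,n}$ or a limit state. For every finite set $\cL$ of links and every measurable $f\geq0$,
\begin{equation}\label{density}
\bE f\leq\e^{C_0(1+\beta)\abs\cL}\,\bE\int f\di U_\cL.
\end{equation}
For every finite set $\cP$ of plaquettes,
\begin{equation}\label{peierls}
\mu\bigl(\norm{U_p-1}>b^{-2}\text{ for all }p\in\cP\bigr)\leq(C_b\e^{-a_b\beta})^{\abs\cP}.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to consider $\mu_{\beta,n}$. Indeed, \eqref{density} is an inequality between measures that can be tested on continuous functions, and the event in~\eqref{peierls} is open.

When the links in $\cL$ vary, $S$ changes by at most $4Nd\abs\cL$. By Lemma~\ref{lemmaPoly}(i) we have $W\leq C^{\abs\cL}\int W\di U_\cL$. So the conditional density of these links, given all the others, is at most $(C\e^{4Nd\beta})^{\abs\cL}$. This proves~\eqref{density}.

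On gauge invariant functions, $\mu_{\beta,n}$ is reflection positive with respect to each pair of opposite coordinate hyperplanes bisecting links; see~\cite{OS} and~\cite[Chapter~2]{Se}. This is where the choice $r=1$ and the antiperiodic conditions in $D_k$ are used. Partition the sites into $v=(n/2)^d$ cubes of $2^d$ sites. Put $\eta=b^{-2}$, and let $\cE_i$ be the event that the $i$'th cube contains a plaquette with $\norm{U_p-1}>\eta$. These events are gauge invariant and are permuted by the reflections in the hyperplanes between the cubes. The chessboard estimate~\cite{FILS} states that for $k$ distinct cubes
\begin{equation}\label{chess}
\mu_{\beta,n}(\cE_{i_1}\cap\dots\cap\cE_{i_k})\leq\mu_{\beta,n}(\cE_1\cap\dots\cap\cE_v)^{k/v}.
\end{equation}

Since $\re\tr(1-U_p)\geq\frac12\norm{1-U_p}^2$, we have $S\geq\eta^2v/2$ on $\cE_1\cap\dots\cap\cE_v$. Choose a neighbourhood $O$ of the identity, independent of $n$, such that $S\leq\eta^2v/4$ when all link variables lie in $O$. We have $W(1)>0$, because $\sin\xi_j\neq0$ for antiperiodic momenta when $n$ is even. Lemma~\ref{lemmaPoly}(i) gives
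\begin{equation*}
Z\geq\e^{-\beta\eta^2v/4}\,C_O^{-dn^d}\sup W.
\end{equation*}
So the right hand side of~\eqref{chess} is at most $(C_O^{d2^d}\e^{-\beta\eta^2/4})^k$.

Each plaquette lies in a cube of one of the $2^d\leq16$ translates of the partition, and a cube contains at most $24$ plaquettes. For one of these partitions, at least $\abs\cP/384$ cubes therefore contain a plaquette from $\cP$. This proves~\eqref{peierls}.
\end{proof}

We call a probability measure on the gauge fields on $\bL$ \emph{$\beta$-regular} if it satisfies~\eqref{density} and~\eqref{peierls}. Theorems~\ref{thm1} and~\ref{thm2} will be proved for all such measures.

\section{Repairing a gauge field}\label{sectRepair}

Let $b$ be a large integer, and assume $n\geq3b$. Cut each coordinate axis at integer points into closed intervals with lengths in $[b,2b]$. A \emph{$k$-cell} is the set of sites in a product of $k$ such intervals and $d-k$ cutting points. The $d$-cells are called \emph{blocks}. In this section $\partial F$ denotes the union of the proper faces of a cell $F$, and all constants are independent of $b$.

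\begin{lemma}\label{lemmaLip}
Let $1\leq k\leq d-1$. For each $\lambda>0$ there exists $\lambda'$ such that the following holds for all large $b$ and all $k$-cells $F$. A map $g\colon\partial F\to G$ which varies by at most $\lambda/b$ along each link has an extension $F\to G$ which varies by at most $\lambda'/b$ along each link.
\end{lemma}
\begin{proof}
For $k=1$, join the two values by a shortest geodesic. Let $k\geq2$. Then $\pi_{k-1}(G)=0$, by our assumption if $k=2$, and by Cartan's theorem $\pi_2(G)=0$ if $k=3$.

Fix a smooth retraction onto $G$ of a neighbourhood of $G$ in the space of matrices. Interpolate $g$ multilinearly on the unit cubes of $\partial F$. The result stays within $C\lambda/b$ of $G$, so for large $b$ it can be retracted. After rescaling we obtain a $C\lambda$-Lipschitz map $\partial[0,1]^k\to G$.

By the Arzel\`a--Ascoli theorem there is a finite set of such maps, such that every other one is within a prescribed small uniform distance of one of them. Each map in the finite set has a continuous extension to $[0,1]^k$, and hence, by approximation and retraction, a Lipschitz extension. To extend the given map, use in a collar the retracted linear homotopy to a nearby member of the finite set. Inside the collar use the rescaled extension of that member. The Lipschitz constant is bounded in terms of $\lambda$, and we restrict the extension to the lattice.
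\end{proof}

\begin{lemma}\label{lemmaFill}
Let $2\leq k\leq d$. For each $\lambda>0$ there exists $\lambda'\geq\lambda$ such that the following holds for all large $b$ and all $k$-cells $F$. A gauge field on the links of $\partial F$ which is $\lambda b^{-2}$-flat on each proper face has a $\lambda'b^{-2}$-flat extension to $F$.
\end{lemma}
\begin{proof}
We first construct $g\colon\partial F\to G$ with $\norm{U^g-1}\leq C/b$ on all links of $\partial F$. Put $g=1$ at the corners, and treat the proper faces $F'$ in order of increasing dimension. By~\eqref{axial} there is a gauge transformation $a$ on $F'$ with $\norm{U^a-1}\leq C/b$. On $\partial F'$ both $U^g$ and $U^a$ are within $C/b$ of the identity, so $ga^{-1}$ varies there by at most $C/b$ along each link. Extend $ga^{-1}$ to a map $\gamma$ on $F'$ by Lemma~\ref{lemmaLip}, and put $g=\gamma a$ on $F'$.

We can now write $U^g=\e^A$ on $\partial F$, with $A$ in the Lie algebra of $G$. Let ${\rm d}A$ be the oriented sum of $A$ around a plaquette. Since $U^g_p=1+{\rm d}A+O(b^{-2})$, we have
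\begin{equation}\label{Abounds}
\norm A\leq Cb^{-1},\qquad\norm{{\rm d}A}\leq Cb^{-2}
\end{equation}
on each proper face. We extend $A$ linearly. Identify $F$ with the sites of $\prod_i[0,b_i]$. For a proper face $F'$ let $\pi_{F'}$ be the coordinate projection onto $F'$. Let $w_{F'}$ be the product, over the coordinates that are constant on $F'$, of $1-x_i/b_i$ or $x_i/b_i$, according as the constant is $0$ or $b_i$. Define
\begin{equation*}
\widetilde A=\sum_{F'}(-1)^{k-\dim F'+1}\,w_{F'}\,\pi_{F'}^*A.
\end{equation*}
Here $w_{F'}$ is evaluated at the initial point of a link. The pullback $\pi_{F'}^*A$ is the value of $A$ on the projected link, and is zero if the link projects to a point.

Let $L_i$ denote linear interpolation between $x_i=0$ and $x_i=b_i$. For links in direction $j$ the definition reads $\widetilde A_j=(1-\prod_{i\neq j}(1-L_i))A_j$. Such a link belongs to $\partial F$ exactly when $x_i\in\{0,b_i\}$ for some $i\neq j$, and there $1-L_i$ vanishes. Hence $\widetilde A=A$ on $\partial F$.

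Pullback commutes with ${\rm d}$, and $w_{F'}$ varies by at most $1/b$ along a link. So $\widetilde A$ satisfies~\eqref{Abounds} on all of $F$, and $\e^{\widetilde A}$ is $Cb^{-2}$-flat. Extend $g$ by $1$ to the interior of $F$ and undo the gauge transformation.
\end{proof}

A block is called \emph{good} if $U$ is $b^{-2}$-flat on it, and \emph{bad} otherwise.

\begin{proposition}\label{propRepair}
If $b$ is large enough, then for every gauge field $U$ there is a gauge field $U'$ which is $\varepsilon$-flat on $\bL$ and agrees with $U$ on the links of all good blocks.
\end{proposition}
\begin{proof}
Keep $U$ on all cells contained in a good block. Put $U'=1$ on the other $1$-cells, and fill the other $k$-cells by Lemma~\ref{lemmaFill}, successively for $k=2,\dots,d$. Distinct $k$-cells meet only in their boundaries, so the extensions are compatible. After these $d-1$ steps we have a $\lambda b^{-2}$-flat field, with $\lambda$ independent of $b$ and $U$. Take $b^2\geq\lambda/\varepsilon$.
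\end{proof}

\section{Fractional moment estimates}\label{sectFM}

We fix $b$ as in Proposition~\ref{propRepair}, assume $n_0\geq3b$, and from now on let constants depend on $b$. A block contains boundedly many plaquettes, and a plaquette lies in at most $2^d$ blocks. Thus~\eqref{peierls} and a union bound give $a>0$ such that
\begin{equation}\label{badblocks}
\mu(\text{all blocks in $\cA$ are bad})\leq(C\e^{-a\beta})^{\abs\cA}
\end{equation}
for every $\beta$-regular $\mu$ and every finite set $\cA$ of blocks.

Fix a finite set $\Lambda\subseteq\bL$, and assign each link of $\Lambda$ to one of the blocks containing it. Let $\cL(\cA)$ be the set of links assigned to the blocks in $\cA$, and define
\begin{equation*}
\rho_\cA(U,z)=\frac{\sup\bigl\{\abs{\det M_\Lambda(\widetilde U,z)}:\widetilde U=U\text{ outside }\cL(\cA)\bigr\}}{\abs{\det M_\Lambda(U,z)}}.
\end{equation*}
Let $x_B$ be the initial corner of the block $B$. For $x,y\in\Lambda$ put
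\begin{equation*}
\tau_{x,y}(\cA)=\min\bigl(\abs{x-x_{B_1}}+\abs{x_{B_1}-x_{B_2}}+\dots+\abs{x_{B_k}-y}\bigr),
\end{equation*}
where the minimum is over the orderings $B_1,\dots,B_k$ of $\cA$. For the empty set, $\tau_{x,y}=\abs{x-y}$. The following deterministic inequality is the central step.

\begin{lemma}\label{lemmaExp}
Let $\abs{\re z}\leq E_0$, and let $U$ be any gauge field for which $M_\Lambda(U,z)$ is invertible. Let $\cD$ be the set of bad blocks meeting $\Lambda$. Then
\begin{equation*}
\norm{R_\Lambda(U,z)(x,y)}\leq\sum_{\cA\subseteq\cD}C^{1+\abs\cA}\,\e^{-\kappa\tau_{x,y}(\cA)}\rho_\cA(U,z),
\end{equation*}
where $C$ does not depend on $\Lambda$, $U$, $z$, $x$, or $y$.
\end{lemma}
\begin{proof}
We omit $\Lambda$ and $z$ from the notation. Let $U'$ be the repaired field, and put $\Gamma=R(U')$. The matrix $M$ is a constant plus a sum of terms which each depend on one link. Hence
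\begin{equation*}
M(U)=M(U')+\sum_{B\in\cD}V_B,
\end{equation*}
where $V_B$ is the contribution of the links assigned to $B$. It acts only on the sites of $B\cap\Lambda$, and $\norm{V_B}\leq C$. Omitting the terms with $B\in\cA$ gives $M(U^\cA)$, where $U^\cA$ equals $U'$ on $\cL(\cA)$ and $U$ elsewhere.

Let $I_B$ index the standard basis vectors at the sites of $B\cap\Lambda$, and let $I_\cA$ be the \emph{disjoint} union of the $I_B$, $B\in\cA$. Let $J$ be the map from $\bC^{I_\cD}$ to functions on $\Lambda$ that sends each index to its basis vector, and put $V=\bigoplus_BV_B$. Then $M(U)=M(U')+JVJ^*$. Define
\begin{equation*}
K=1+VJ^*\Gamma J,
\end{equation*}
and let $K^\cA$ be obtained by deleting the rows and columns in $I_\cA$. Since $V$ is block diagonal, the identity $\det(1+XX')=\det(1+X'X)$ gives $\det K^\cA=\det M(U^\cA)/\det M(U')$. In particular $K$ is invertible, and
\begin{equation}\label{ratio}
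\abs{\det K^\cA}\leq\rho_\cA\abs{\det K}.
\end{equation}

Let $u$ and $v$ be standard basis vectors at $x$ and $y$. Add an index $0$ and form
\begin{equation*}
\widehat K=\begin{bmatrix}u^*\Gamma v&u^*\Gamma J\\ VJ^*\Gamma v&K\end{bmatrix}.
\end{equation*}
We have $R(U)=\Gamma-\Gamma JK^{-1}VJ^*\Gamma$. By the Schur complement formula,
\begin{equation}\label{cramer}
\ip u{R(U)v}\det K=\det\widehat K.
\end{equation}
Place row $0$ at $x$, column $0$ at $y$, and the rows and columns in $I_B$ at $x_B$. Let $d_{ij}$ be the distance from row $i$ to column $j$. Lemma~\ref{lemmaCT} and the bound $\abs{I_B}\leq C$ give
\begin{equation}\label{entries}
\abs{\widehat K_{ij}}\leq C\e^{-2\kappa d_{ij}},\qquad\sum_j\e^{-\kappa d_{ij}}\leq C.
\end{equation}

Expand $\det\widehat K$ as a sum over permutations. For each permutation there is a smallest $\cA\subseteq\cD$ such that $\{0\}\cup I_\cA$ is invariant. Call a permutation of $\{0\}\cup I_\cA$ \emph{connected} if it has no invariant set $\{0\}\cup I_{\cA'}$ with $\cA'\subsetneq\cA$. The permutations with a given smallest set $\cA$ are exactly the products of a connected permutation of $\{0\}\cup I_\cA$ and an arbitrary permutation of $I_{\cD\setminus\cA}$. Therefore
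\begin{equation}\label{expansion}
\det\widehat K=\sum_{\cA\subseteq\cD}w(\cA)\det K^\cA,\qquad
w(\cA)=\sum_{\sigma\text{ connected}}\sgn(\sigma)\prod_{i\in\{0\}\cup I_\cA}\widehat K_{i\sigma(i)}.
\end{equation}

A connected $\sigma$ defines a directed multigraph. Its vertices are the blocks in $\cA$, a source representing row $0$, and a sink representing column $0$. It has one edge from row $i$ to column $\sigma(i)$ for each $i$. The cycle of $\sigma$ through $0$ joins the source to the sink. The blocks in their component form an invariant set together with $0$, so the graph is connected.

At each block the numbers of incoming and outgoing edges agree. Hence there is an Euler trail from the source to the sink. It visits all blocks in $\cA$, so the triangle inequality gives $\sum_id_{i\sigma(i)}\geq\tau_{x,y}(\cA)$. By~\eqref{entries},
\begin{equation*}
\abs{w(\cA)}\leq\e^{-\kappa\tau_{x,y}(\cA)}\prod_{i\in\{0\}\cup I_\cA}\Bigl(C\sum_j\e^{-\kappa d_{ij}}\Bigr)
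\leq C^{1+\abs\cA}\e^{-\kappa\tau_{x,y}(\cA)}.
\end{equation*}
The lemma now follows from~\eqref{ratio}, \eqref{cramer}, and~\eqref{expansion}.
\end{proof}

In the next result the spectral parameter may be random. This will replace the independence of distant boxes.

\begin{proposition}\label{propFM}
There exist $s\in(0,1)$ and $\beta_0,C,c>0$ such that the following holds for every $\beta$-regular measure with $\beta\geq\beta_0$ and every finite $\Lambda\subseteq\bL$. Let $z$ be a measurable function of the links which are not links of $\Lambda$, with $\abs{\re z}\leq E_0$. Then $M_\Lambda(U,z)$ is almost surely invertible, and
\begin{equation*}
\bE\norm{R_\Lambda(U,z)(x,y)}^s\leq C\e^{-c\abs{x-y}},\qquad x,y\in\Lambda.
\end{equation*}
\end{proposition}
\begin{proof}
When the other links are fixed, $\det M_\Lambda$ is a polynomial of partial degree at most $2\nu N$ in the links of $\Lambda$. By Lemma~\ref{lemmaCT} it is non-zero when they all equal $1$. So it vanishes only on a Haar null set, and by~\eqref{density} it is almost surely non-zero.

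Apply~\eqref{density} and Lemma~\ref{lemmaPoly}(ii) to the links in $\cL(\cA)$, of which there are at most $C\abs\cA$. This gives
\begin{equation*}
\bE\rho_\cA^{s_0}\leq\e^{C_1(1+\beta)\abs\cA}.
\end{equation*}
Choose $0<s\leq s_0/2$ such that $C_1s/s_0\leq a/4$, with $a$ from~\eqref{badblocks}. This choice does not depend on $\beta$. By the Cauchy--Schwarz and Jensen inequalities,
\begin{equation*}
\bE\bigl(1_{\{\cA\subseteq\cD\}}\rho_\cA^s\bigr)
\leq\mu(\cA\subseteq\cD)^{1/2}\bigl(\bE\rho_\cA^{s_0}\bigr)^{s/s_0}
\leq(C\e^{-a\beta/4})^{\abs\cA}.
\end{equation*}
Raise the inequality in Lemma~\ref{lemmaExp} to the power $s$ and use $(\sum t_i)^s\leq\sum t_i^s$. We obtain
\begin{equation*}
\bE\norm{R_\Lambda(x,y)}^s\leq C\sum_\cA\zeta^{\abs\cA}\e^{-s\kappa\tau_{x,y}(\cA)},\qquad\zeta=C\e^{-a\beta/4}.
\end{equation*}
Bound the sum over sets by the sum over sequences $B_1,\dots,B_k$, and apply the triangle inequality to half of the exponent. The right hand side is then at most
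\begin{equation*}
C\e^{-s\kappa\abs{x-y}/2}\sum_{k=0}^\infty\Bigl(\zeta\sum_{w\in\bZ^d}\e^{-s\kappa\abs w/2}\Bigr)^k.
\end{equation*}
For large $\beta$ the series is at most $2$.
\end{proof}

\section{Anderson localization}\label{sectLoc}

In this section and the next, $\mu$ is $\beta$-regular with $\beta\geq\beta_0$. For $\Lambda=\Lambda_L(x)$ put
\begin{equation*}
\varphi_x(z)=\norm{1_{\partial\Lambda}R_\Lambda(z)1_x}_{\rm HS},
\end{equation*}
where HS denotes the Hilbert--Schmidt norm. Summing the estimate in Proposition~\ref{propFM}, we find $c_1>0$ such that
\begin{equation}\label{phi}
\bE\norm{R_\Lambda(z)1_x}^s\leq C,\qquad\bE\varphi_x(z)^s\leq C\e^{-c_1L}
\end{equation}
for every $z$ allowed there. By~\eqref{geom},
\begin{equation}\label{geom2}
(H-z)R_\Lambda(z)1_x=1_x+Y1_{\partial\Lambda}R_\Lambda(z)1_x.
\end{equation}
For non-real $z$ this implies
\begin{equation}\label{approx}
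\norm{(H-z)^{-1}1_x-R_\Lambda(z)1_x}\leq C\varphi_x(z)/\abs{\im z}.
\end{equation}

Define $\theta$ by $\theta^s=\e^{-c_1L/2}$. Let $\Sigma_x$ be the set of $E\in[-E_0,E_0]$ for which $M_\Lambda(E)$ is not invertible or $\varphi_x(E)\geq\theta$.

\begin{lemma}\label{lemmaTwo}
If $L\geq1$ and $\abs{x-y}>2L$, then $\mu(\Sigma_x\cap\Sigma_y\neq\emptyset)\leq CL^d\e^{-c_1L/2}$.
\end{lemma}
\begin{proof}
We have $\Sigma_x=\{E\in[-E_0,E_0]:q_x(E)\leq0\}$, where
\begin{equation*}
q_x(E)=\theta^2\abs{\det M_\Lambda(E)}^2-\norm{1_{\partial\Lambda}(\adj M_\Lambda(E))1_x}_{\rm HS}^2.
\end{equation*}
This is a polynomial in $E$ of degree $2\nu N\abs\Lambda$, with leading coefficient $\theta^2$. List the real parts of its zeros in increasing order, move each to the nearest point of $[-E_0,E_0]$, and add the point $-E_0$. We get at most $CL^d$ numbers $E_{x,i}$, which are continuous functions of the links of $\Lambda_L(x)$.

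If $\Sigma_x\cap\Sigma_y$ is non-empty, its smallest point is $-E_0$ or a zero of $q_x$ or $q_y$. So some $E_{y,i}$ lies in $\Sigma_x$, or some $E_{x,i}$ lies in $\Sigma_y$. The two boxes are disjoint, so Proposition~\ref{propFM} and~\eqref{phi} apply to $\Lambda_L(x)$ with $z=E_{y,i}$. Markov's inequality gives $\mu(E_{y,i}\in\Sigma_x)\leq C\theta^{-s}\e^{-c_1L}$. The same holds with $x$ and $y$ interchanged, and we sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Proposition~\ref{propFM}, \eqref{phi}, and~\eqref{approx},
\begin{equation*}
\bE\norm{(H-z)^{-1}(y,x)}^s\leq C\e^{-c\abs{x-y}}+C\abs{\im z}^{-s}\e^{-c_1L}.
\end{equation*}
Letting $L\to\infty$ proves~(i).

In~(ii) we may assume $\abs{x-y}\geq3$. Let $L$ be the largest integer with $2L<\abs{x-y}$, and suppose that $\Sigma_x\cap\Sigma_y=\emptyset$. Consider first a torus, and let $\psi_k$ be an orthonormal basis of eigenfunctions of $H$, with eigenvalues $\lambda_k$. If $\lambda_k\in[-E_0,E_0]\setminus\Sigma_x$, we pair~\eqref{geom2} at $z=\lambda_k$ with $\psi_k$ and get
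\begin{equation*}
\abs{\psi_k(x)}\leq C\theta\norm{1_{\Lambda_{L+1}(x)}\psi_k}.
\end{equation*}
Each eigenvalue in $[-E_0,E_0]$ satisfies this bound or the corresponding bound at $y$. Since $\sum_k\abs{\psi_k(w)}^2=\nu N$ for every site $w$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{fbound}
\norm{f(H)(x,y)}\leq\sum_{\abs{\lambda_k}<E_0}\abs{\psi_k(x)}\abs{\psi_k(y)}\leq C\theta L^{d/2}
\end{equation}
for all $f$ as in~(ii).

On $\bZ^d$ the same argument applies to the self-adjoint compressions of $H$ to large cubes. These converge strongly to $H$, so the final bound in~\eqref{fbound} holds for continuous $f$. It extends to Borel $f$ by regularity of the spectral measures. On the exceptional event of Lemma~\ref{lemmaTwo} we use $\norm{f(H)}\leq1$. This proves~(ii).

By~(ii), almost surely
\begin{equation*}
\sum_y\e^{c\abs{x-y}/2}\sup_f\norm{f(H)(y,x)}<\infty\quad\text{for all }x.
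\end{equation*}
Taking $f(\lambda)=\e^{-\I t\lambda}1_{(-E_0,E_0)}(\lambda)$ and using the RAGE theorem excludes continuous spectrum in $(-E_0,E_0)$. Taking $f=1_{\{E\}}$ shows that the columns of each eigenprojection decay exponentially. They span the eigenspace, and the Gram--Schmidt procedure gives~(iii).
\end{proof}

\section{The overlap operator}\label{sectOv}

We approximate each column of $\sgn H$ by a strictly local expression.

\begin{lemma}\label{lemmaSign}
Let $\Lambda=\Lambda_L(x)$ and $t=\e^{-c_1L}$, and define
\begin{equation*}
X_L(U)=\frac1\pi\int_{t\leq\abs u\leq1/t}R_\Lambda(U,\I u)1_x\di u.
\end{equation*}
Then
\begin{equation*}
\bE\sup_{\widetilde U}\norm{(\sgn H(\widetilde U))1_x-X_L(U)}\leq C\e^{-cL},
\end{equation*}
where $\widetilde U$ runs over the fields that agree with $U$ on the links of $\Lambda$.
\end{lemma}
\begin{proof}
Put
\begin{equation*}
f_t(\lambda)=\frac1\pi\int_{t\leq\abs u\leq1/t}\frac{\di u}{\lambda-\I u}
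=\frac2\pi\int_t^{1/t}\frac{\lambda\di u}{\lambda^2+u^2}.
\end{equation*}
The last expression, with the integral taken over $(0,\infty)$, equals $\sgn\lambda$. For $\lambda\neq0$ the part over $(0,t)$ has modulus $\frac2\pi\arctan(t/\abs\lambda)\leq t/\abs{\lambda-\I t}$. Hence
\begin{equation*}
\abs{\sgn\lambda-f_t(\lambda)}\leq\frac t{\abs{\lambda-\I t}}+t\abs\lambda.
\end{equation*}
The estimate~\eqref{approx} holds for $H(\widetilde U)$, with the same $R_\Lambda$ and $\varphi_x$ as for $U$. Using it together with the spectral theorem, we get
\begin{equation*}
\norm{(\sgn H(\widetilde U))1_x-X_L(U)}
\leq t\norm{R_\Lambda(\I t)1_x}+C\varphi_x(\I t)+Ct
+C\int_{t\leq\abs u\leq1/t}\varphi_x(\I u)\frac{\di u}{\abs u}.
\end{equation*}
The right hand side does not depend on $\widetilde U$. For $\abs u\geq t$ we have $\norm{R_\Lambda(\I u)}\leq1/t$, so~\eqref{phi} gives
\begin{equation*}
\bE\norm{R_\Lambda(\I t)1_x}\leq Ct^{s-1},\qquad
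\bE\varphi_x(\I u)\leq Ct^{s-1}\e^{-c_1L}=Ct^s.
\end{equation*}
The expectation in the lemma is therefore at most $C(1+L)\e^{-sc_1L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For any $t>0$, Theorem~\ref{thm1}(i) gives
\begin{equation*}
\bE\norm{1_{\{0\}}(H)1_x}^s\leq t^s\,\bE\norm{(H-\I t)^{-1}1_x}^s\leq Ct^s.
\end{equation*}
Thus $H$ is almost surely injective. Then $(\sgn H)^2=1$, which gives the Ginsparg--Wilson relation. The estimate~\eqref{loc2} follows from Lemma~\ref{lemmaSign} and the triangle inequality. For~\eqref{loc1} we may assume $\abs{x-y}\geq2$. Take $L=\abs{x-y}-1$ in the lemma, note that $1_yX_L=0$, and use that $\sgn H$ is self-adjoint.
\end{proof}

\section{Absence of a gap and breakdown of localization}\label{sectNeg}

In this section $d=4$, $G=SU(N)$, $-2r<m<0$, and $\mu$ is a limit state.

\subsection{The spectrum}

We use the lattice index theorem~\cite{Ad}. Let $U^{(n)}$ be obtained by parallel transport along the links from a fixed smooth $SU(N)$ connection on the four-torus. The theorem states that, for large $n$, the number $\frac12\Tr\sgn H(U^{(n)})$ equals the second Chern number of the bundle, up to sign.

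\begin{proof}[Proof of Theorem~\ref{thm3}(i)]
Take a bundle with non-zero second Chern number. The fields $U^{(n)}$ are $Cn^{-2}$-flat. For large $n$, Lemma~\ref{lemmaGap} shows that neither $H(U^{(n)})$ nor $H(1)$ has spectrum in $[-E_0,E_0]$. Since $\Tr\sgn H(1)=0$, they have different numbers of negative eigenvalues. Along a path of gauge fields from $1$ to $U^{(n)}$, some eigenvalue therefore takes every value in $[-E_0,E_0]$. So each such value lies in the spectrum for some periodic field on $\bZ^4$.

Let $\cL$ be a finite set of links, and let $O\subseteq G^\cL$ be open and non-empty. By Lemma~\ref{lemmaPoly}(i) and the bound on the variation of $S$, the conditional $\mu_{\beta,n}$-probability of $O$, given the other links, is at least some $\delta>0$ independent of $n$. Hence, under $\mu$, the probability that the field avoids $\overline O$ on each of $k$ disjoint translates of $\cL$ is at most $(1-\delta)^k$.

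It follows that the translates of $U$ are almost surely dense in the space of all gauge fields. Since $H$ is strongly continuous in the field, $\sigma(H(U))$ then contains the spectrum for every other field, and so contains $[-E_0,E_0]$. Finally let $E_0\to\Delta$.
\end{proof}

\subsection{The index}

\begin{lemma}\label{lemmaErg}
Almost every ergodic component of $\mu$ is $\beta$-regular.
\end{lemma}
\begin{proof}
The component $\mu_U$ containing $U$ is determined by the ergodic averages of continuous local functions, so it is unchanged when finitely many links are changed. In~\eqref{density} we may therefore multiply $f$ by any non-negative function of $\mu_U$, and take this function out of the integral over $U_\cL$. Using a countable dense set of $f$ gives~\eqref{density} for almost every $\mu_U$.

Let $\cE$ be the event in~\eqref{peierls}, and let $\delta$ be the right hand side there. By the ergodic theorem, $\bE(\mu_U(\cE)^k)$ is a limit of averages of the probabilities that $k$ translates of $\cE$ all occur. The corresponding translates of $\cP$ are disjoint, except for a vanishing fraction of the terms. Hence $\bE(\mu_U(\cE)^k)\leq\delta^k$ for all $k$, and so $\mu_U(\cE)\leq\delta$ almost surely.
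\end{proof}

\begin{lemma}\label{lemmaAtom}
Consider a translation invariant $\beta$-regular measure and the operator~\eqref{H} with any mass. Then a given $E\in\bR$ is almost surely not an eigenvalue.
\end{lemma}
\begin{proof}
Here constants may depend on $\beta$, $E$, and the mass. Close a cube $\Lambda$ to a torus, with scalar phases $\e^{\I\vartheta_j}$ on the added links in direction $j$. Call the resulting operator $H^\vartheta(U)$. By Fourier transformation, the mean over $\vartheta$ of $\log\abs{\det(H^\vartheta(1)-E)}$ is $2N\abs\Lambda$ times the mean of $\log\abs{\omega-E^2}$. The latter is finite, since $\omega$ in~\eqref{Delta} is a non-constant trigonometric polynomial.

Fix $\vartheta$ with $\abs{\det(H^\vartheta(1)-E)}\geq\e^{-C\abs\Lambda}$. Lemma~\ref{lemmaPoly}(ii), \eqref{density}, and Jensen's inequality give
\begin{equation*}
\bE\log\abs{\det(H^\vartheta(U)-E)}\geq-C\abs\Lambda.
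\end{equation*}
The eigenvalues are bounded, so for $0<t<1$ the expected number of them in $(E-t,E+t)$ is at most $C\abs\Lambda/\log(1/t)$. As $\Lambda$ grows, the expected counting measure divided by $\abs\Lambda$ converges weakly to the density of states, because its moments converge. Hence $\bE\tr1_{\{E\}}(H)(x,x)=0$ for all $x$.
\end{proof}

Let $\Theta(x)\in SU(2)$ be the unit quaternion in the direction of $x-(\frac12,\frac12,\frac12,\frac12)$, acting on an auxiliary factor $\bC^2$. We use two known facts. First, let $P$ be an orthogonal projection such that $P-\Theta P\Theta^*$ is in the Schatten class of order five. Then
\begin{equation*}
\ind P=\Tr(P-\Theta P\Theta^*)^5
\end{equation*}
is an integer, equal up to sign to the Fredholm index of $P\Theta P$ on the range of $P$; see~\cite{ASS}. Second, for $U=1$ the index of $P_{m,0}$ is the second Chern number of the negative bands, which is $\pm N$; see~\cite[section~2.2.4 and Chapter~6]{PS}. The computation there is for $r=1$, but multiplying $m$ and $r$ by a common positive factor keeps the gap open.

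\begin{proof}[Proof of Theorem~\ref{thm3}(ii)]
By Lemma~\ref{lemmaErg} it suffices to consider an ergodic $\beta$-regular measure. Suppose that $P=P_{m',E}$ satisfies~\eqref{unif}. The kernel of $P-\Theta P\Theta^*$ is $P(x,y)\otimes(1-\Theta(x)\Theta(y)^*)$, and
\begin{equation*}
\norm{1-\Theta(x)\Theta(y)^*}\leq C\abs{x-y}/(1+\abs x).
\end{equation*}
The part of the kernel with $y-x=w$ thus has expected Schatten norm of order five at most $C\abs w\e^{-c\abs w/5}$. So $\ind P$ is almost surely defined. Translating $\Theta$ changes it by a compact operator, so by ergodicity $\ind P$ is almost surely constant. Taking expectations, and writing $x_5=x_0$, we get
\begin{equation}\label{series}
\ind P=\sum_{x_0,\dots,x_4}\bE\tr\Bigl(\prod_{i=0}^4P(x_i,x_{i+1})\Bigr)\,
\tr\Bigl(\prod_{i=0}^4\bigl(1-\Theta(x_i)\Theta(x_{i+1})^*\bigr)\Bigr).
\end{equation}
By H\"older's inequality, and since $\sum_x(1+\abs x)^{-5}<\infty$, this series has a summable majorant that depends only on the constants in~\eqref{unif}.

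For $P_{m,0}$ these constants are uniform in $\beta\geq\beta_0$, by Theorem~\ref{thm2}. The first trace in~\eqref{series} is a bounded gauge invariant function of $U$. It is continuous at $U=1$ in the product topology, since $0\notin\sigma(H(1))$. By~\eqref{axial}, and~\eqref{peierls} with $b$ arbitrarily large, its expectation tends to its value at $U=1$ as $\beta\to\infty$, uniformly over $\beta$-regular measures. Since the index is an integer, $\ind P_{m,0}=\pm N$ for all large $\beta$.

By Lemma~\ref{lemmaAtom}, $P_{m',E}$ is almost surely strongly continuous at each given $(m',E)$. So each term in~\eqref{series} is continuous in $(m',E)$, and the index is constant on any connected set where~\eqref{unif} holds with fixed constants. For large $E$ we have $P_{m,E}=1$, whose index is zero. This proves the first assertion.

For mass $m'\geq m_+$ we have $\re\ip u{\alpha_0Hu}\geq m'\norm u^2$ for every gauge field. The operators $H/m'$ are thus uniformly bounded and have the gap $(-1,1)$. By the Combes--Thomas argument, \eqref{unif} holds with fixed constants on $[m_+,\infty)\times\{0\}$. As $m'\to\infty$, $P_{m',0}$ tends to $(1-\alpha_0)/2$, for which~\eqref{series} vanishes. Hence $\ind P_{m_+,0}=0$, which proves the second assertion.
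\end{proof}

\end{document}
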